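\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oline}[1]{\overline{#1}}
\newcommand{\mcl}{\mathcal}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Differentiability of the effective Hamiltonian]{Differentiability of the effective Hamiltonian for one-dimensional Hamilton-Jacobi equations with stochastic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a convex Hamilton-Jacobi equation on the line, driven by Gaussian noise that is white in time and has finite range in space. We prove that the effective Hamiltonian is continuously differentiable or, equivalently, that the shape function is strictly convex. This holds for every convex Hamiltonian with superlinear power growth, even one with corners, and for every nonzero strength of the noise.
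\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-scale behavior of the equation
\begin{equation}\label{E:main}
	du + H(u_x)\,dt = dW(x,t) \quad \text{in } \RR \times (0,\infty),
\end{equation}
where $H : \RR \to \RR$ is convex and superlinear, and
\[
	W(x,t) := \int_0^t \int_\RR \rho(x-y)\, \xi(dy\,ds)
\]
for a space-time white noise $\xi$ on a probability space $(\Omega, \mathbf F, \PP)$. Expanding $\xi$ in an orthonormal basis of $L^2(\RR)$ gives $dW = \sum_i f^i(x)\,dB^i$. This is the type of forcing studied by Cardaliaguet and Seeger \cite{CS}, here with infinitely many Brownian motions, so that distant regions are forced independently.

The H\"older estimates of \cite{CS} were motivated by homogenization, that is, by the convergence of $u^\eps(x,t) := \eps u(x/\eps,t/\eps)$ to a solution of a deterministic equation
\begin{equation}\label{E:effective}
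	\oline u_t + \oline H(\oline u_x) = 0.
\end{equation}
For convex equations, the effective Hamiltonian $\oline H$ is produced by a subadditive limit, which gives its convexity and growth but little else. In particular, it does not exclude corners. A corner of $\oline H$ at $p$ would mean that a whole interval of characteristic velocities is attached to the slope $p$. It is expected that the noise rules this out, and we prove that it does.

\subsection{Main results}
We assume that, for some $K > 1$ and $q > 1$,
\begin{equation}\label{A:H}
	H \text{ is convex and} \quad \frac1K |p|^q - K \le H(p) \le K|p|^q + K \quad \text{for all } p \in \RR,
\end{equation}
and that
\begin{equation}\label{A:rho}
	\rho \in C_c^\infty(\RR) \quad \text{and} \quad \rho \not\equiv 0.
\end{equation}
Let $L := H^*$. The action of a path $\gamma$ on $[s,t]$, and the minimal action between two space-time points $P = (x,s)$ and $Q = (z,t)$, are
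\[
	\mcl A(\gamma) := \int_s^t L(\dot\gamma_r)\,dr + \int_s^t dW(\gamma_r,r) \quad \text{and} \quad A(P,Q) := \min_{\gamma_s = x,\ \gamma_t = z} \mcl A(\gamma).
\]
The solution of \eqref{E:main} with Lipschitz initial datum $u_0$ is given by the control formula $u(Q) = \min_x \{ u_0(x) + A((x,0),Q)\}$. The effective Lagrangian, also called the shape function, and the effective Hamiltonian are
\begin{equation}\label{E:Lbar}
	\oline L(v) := \lim_{t \to \infty} \frac1t\, \EE A\big((0,0),(vt,t)\big) \quad \text{and} \quad \oline H := \oline L^{\,*}.
\end{equation}
The passage from \eqref{E:Lbar} to \eqref{E:effective} goes through the control formula, as in \cite{Sch,See}, and plays no part below.

\begin{theorem}\label{T:main}
Assume \eqref{A:H} and \eqref{A:rho}. Then $\oline L$ is strictly convex on $\RR$. Equivalently, $\oline H \in C^1(\RR)$.
\end{theorem}

Neither differentiability nor strict convexity is required of $H$, and $\rho$ may be arbitrarily small. If $\rho \equiv 0$, then $\oline H = H$, so the regularity is an effect of the forcing. The theorem has the following consequences.

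\begin{theorem}\label{T:apps}
Assume \eqref{A:H} and \eqref{A:rho}.
\begin{enumerate}[(a)]
\item Fix $v \in \RR$. With probability one,
\[
	\lim_{t \to \infty} \frac1t \sup_\gamma \max_{0 \le s \le t} |\gamma_s - vs| = 0,
\]
where the supremum is over all minimizers from $(0,0)$ to $(vt,t)$.
\item If $H(p) - \lambda p^2/2$ is convex for some $\lambda > 0$, then $\oline H'$ is a homeomorphism of $\RR$. Thus slopes and characteristic velocities are in one-to-one correspondence.
\end{enumerate}
\end{theorem}

Here is an outline of the proof of Theorem \ref{T:main}. If $\oline L$ has a flat piece, we may assume that $\oline L \ge 0$ and that it vanishes exactly on $[-1,1]$. Let $b(t)$ be the largest mean action over time $t$ for velocities in $[-1/2,1/2]$. We combine three observations.
\begin{enumerate}[(i)]
\item Lateral motion is cheap, so a minimizer can choose the best of $2^m$ independent regions. Because the action is a concave function of a Gaussian field, its fluctuations are then at most of order $b/\sqrt m$, with $b$ evaluated at a time $2^m$ times larger. For a similar reason, $b$ grows at least like $\sqrt{\log t}$.
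\item A long minimizer with the extreme velocity $1$ is almost straight. If $f_j$ denotes the entropy, per step, of its trajectory at the $j$-th scale, then $\sum_j f_j^2$ is small.
\item By crossing this minimizer with short ones, the growth of $b$ from one scale to the next is bounded, essentially, by the product of the fluctuations and $f_j$.
\end{enumerate}
When (iii) is summed over $m$ scales, the factor $\sqrt m$ from the Cauchy-Schwarz inequality cancels the factor $1/\sqrt m$ from (i). As a result, $b$ grows more slowly than any power of $\log t$, which contradicts (i).

Step (iii) needs paths to cross, and so it is restricted to one space dimension. We do not treat higher dimensions or second-order equations.

\subsection{Background}
Seeger \cite{See} proved homogenization for convex first-order equations with stochastic forcing, and the scale-invariant estimates behind that result were extended to nonconvex and second-order equations in \cite{CS}. For convex equations in dynamic random media, see Schwab \cite{Sch} and Jing, Souganidis, and Tran \cite{JST}.

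The shape function is also central to the ergodic theory of \eqref{E:main}. On the torus, this theory is due to E, Khanin, Mazel, and Sinai \cite{EKMS} and Iturriaga and Khanin \cite{IK}. On the line, Bakhtin, Cator, and Khanin \cite{BCK} and Bakhtin \cite{B} treated the quadratic Hamiltonian, with Poisson and kick forcing. In that case, shear invariance makes $\oline L$ an explicit parabola. For general $H$ there is no such formula, and strict convexity is an expected property of $\oline L$; see Bakhtin and Khanin \cite{BK}. Bakhtin and Dow \cite{BD} used shear invariance to prove that $\oline L$ is \emph{differentiable} for general Lagrangians in dynamic environments. Their argument bounds the curvature of $\oline L$ from above and does not exclude flat pieces. We use it in Theorem \ref{T:apps}(b).

Strict convexity is a long-standing question in first- and last-passage percolation as well \cite{ADH}, and it can fail for weights with atoms \cite{DL}. It was recently obtained for undirected planar first-passage percolation with exponential weights in the preprint \cite{OAI}. That is the closest result we know. It concerns a different model and is not used here.

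Several ingredients of the proof are borrowed. The principle that disorder removes first-order transitions goes back to Imry and Ma, and to Aizenman and Wehr \cite{AW}. The exchange of crossing paths is classical in planar percolation \cite{AlW}. The comparison of two independent copies in Lemma \ref{L:first} is that of Dekking and Host \cite{DH}, and the rate in Lemma \ref{L:good}(c) is of the type proved by Alexander \cite{A}. Ehrhard's inequality was applied to the fluctuations of convex functions by Paouris and Valettas \cite{PV}. Lemma \ref{L:entropy} is a square-summable version of the entropy bound of Birman and Solomyak \cite{BS}. For logarithmic lower bounds related to Lemma \ref{L:gain}(a), see \cite{NP,N}.

\subsection{Organization of the paper}
Section \ref{S:prelim} collects the basic properties of the action and proves an entropy estimate for paths. The fluctuation bounds that follow from a flat piece are obtained in Section \ref{S:fluct}. In Section \ref{S:proof}, we compare different scales and prove Theorem \ref{T:main}. Theorem \ref{T:apps} is proved in Section \ref{S:apps}. Appendix \ref{S:app} contains the estimates on stochastic integrals.

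\subsection{Notation}
We set $q' := q/(q-1)$. A path is a $W^{1,q'}$ function on a compact time interval, and is identified with its graph. The origin of space-time is denoted by $0$, and the noise is defined for all times $t \in \RR$. The letters $C$ and $c$ denote positive constants that depend only on $L$ and $\rho$ and may change from line to line. The Shannon entropy of a discrete random variable $Z$ is $\Ent(Z)$.

\section{Preliminaries}\label{S:prelim}

\subsection{The action}
As in \cite{CS}, the integral of the noise along a path is defined by integrating by parts:
\begin{equation}\label{E:ibp}
	\int_s^t dW(\gamma_r,r) := W(\gamma_t,t) - W(\gamma_s,s) - \int_s^t W_x(\gamma_r,r)\,\dot\gamma_r\,dr.
\end{equation}
It is additive under concatenation and continuous in $s$ and $t$. For deterministic $\gamma$, it equals the Wiener integral $\int_s^t\!\int \rho(\gamma_r - y)\,\xi(dy\,dr)$, which has variance $\|\rho\|_{L^2}^2 (t-s)$. The actions of the paths in a rectangle $I \times [s,t]$ depend only on the restriction of $\xi$ to $I' \times [s,t]$, where $I'$ is a fixed neighborhood of $I$ determined by the support of $\rho$.

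The action is continuous on $W^{1,q'}$, so all infima below can be taken over countable families. Minimizers exist by Lemma \ref{L:app}, and their sub-paths are minimizers. If two paths meet, then exchanging them at the meeting point does not change the sum of their actions.

We use two Gaussian inequalities, both of which can be found in \cite{Bog}.

\begin{lemma}\label{L:gauss}
Let $X$ be the infimum of $\mcl A$ over a deterministic nonempty family of paths of duration at most $t$, and assume that $X$ is almost surely finite.
\begin{enumerate}[(a)]
\item For all $y > 0$, $\PP(|X - \EE X| > y) \le 2 e^{-cy^2/t}$.
\item There is a convex nondecreasing $\varphi : \RR \to \RR$ such that $X$ has the law of $-\varphi(g)$, where $g$ is a standard normal variable.
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $-X$ is a supremum of affine functions of $\xi$. Part (a) is the Gaussian concentration inequality. Ehrhard's inequality \cite{Ehr} states that $y \mapsto \Phi^{-1}(\PP(-X \le y))$ is concave, where $\Phi$ is the distribution function of $g$. Its inverse is the function $\varphi$ in (b).
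\end{proof}

\subsection{The mean action}
For $t > 0$, define $a(x,t) := \EE A(0,(x,t))$. By stationarity, $\EE A(P,Q) = a(Q-P)$.

\begin{lemma}\label{L:mean}
The function $a$ is subadditive, and $a(\cdot,t)$ is convex. The limit in \eqref{E:Lbar} exists, $\oline L$ is convex, $c|v|^{q'} - C \le \oline L(v) \le L(v)$, and
\[
	a(x,t) \ge \Lambda(x,t) := t\, \oline L(x/t).
\]
\end{lemma}

\begin{proof}
Concatenation gives subadditivity, and the straight path gives $a(x,t) \le tL(x/t)$. By Lemma \ref{L:app}(b) and Jensen's inequality, $a(x,t) \ge t(c|x/t|^{q'} - C)$ for integer $t$. Fekete's lemma now yields $\oline L(v) = \inf_t a(vt,t)/t$ and the stated bounds.

A minimizer from $(0,0)$ to $(x+h,t)$ meets a minimizer from $(h,0)$ to $(x,t)$. Exchanging them and taking expectations gives $a(x+h,t) + a(x-h,t) \ge 2a(x,t)$. Hence $a(\cdot,t)$ is convex, and so is $\oline L$.
\end{proof}

\subsection{Normalization and large-scale estimates}\label{SS:norm}
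Subtracting an affine function from $L$ does not change the minimizers, and subtracts the same function from $\oline L$. A change of variables $x = v_0 t + wx'$, with $w \ne 0$, leads to a model of the same type, with Lagrangian $L(v_0 + w\,\cdot)$ and kernel $|w|^{1/2}\rho(w\,\cdot)$. We may therefore assume that
\begin{equation}\label{A:norm}
	\oline L \ge 0 \quad \text{and} \quad \oline L(0) = 0.
\end{equation}
Then $a \ge 0$, and $\Lambda(x,t)$ does not increase when $t$ is increased or when $x$ is moved toward $0$.

If $\oline L$ is not strictly convex, then it is affine on some maximal interval, which is bounded by Lemma \ref{L:mean}. In that case, we may arrange that
\begin{equation}\label{A:flat}
	\oline L \ge 0 \quad \text{and} \quad \{\oline L = 0\} = [-1,1].
\end{equation}
Our goal is to show that \eqref{A:flat} is impossible.

\begin{lemma}\label{L:good}
Assume \eqref{A:norm}. There is a constant $D \ge 1$ and, for all large real $n$, an event $G_n$ with $\PP(G_n) \ge 1 - e^{-n^{1/6}}$, on which the following hold for all $P = (x,s)$ and $Q = (z,t)$ in $[-n^{11},n^{11}]^2$ with $s < t$.
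\begin{enumerate}[(a)]
\item $A(P,Q) \ge \Lambda(z-x,t-s+4) - C(t-s+n)^{3/5}$.
\item If $n \le R \le n^{11}$ and $t - s \le R$, then every path from $P$ to $Q$ that leaves $[x-DR,x+DR]$ has action at least $R$.
\item If \eqref{A:flat} holds, $t-s \ge n$, and $|z-x| \le t-s$, then $A(P,Q) \le C(t-s)^{3/5}$.
\end{enumerate}
Moreover, if \eqref{A:flat} holds, then
\begin{equation}\label{E:rate}
	a(x,t) \le Ct^{3/5} \quad \text{for } t \ge 1 \text{ and } |x| \le t.
\end{equation}
\end{lemma}

\begin{proof}
Call a straight path \emph{short} if its duration is in $[1,2]$ and its displacement is at most $10$. Let $G_n$ be the event that, in $[-2n^{12},2n^{12}]^2$, every short path has action at most $n^{3/5}$, and
\begin{equation}\label{E:lattice}
	|A(P,Q) - a(Q-P)| \le (t-s+n)^{3/5} \quad \text{for all } P,Q \in \ZZ^2 \text{ with } s < t.
\end{equation}
The bound on $\PP(G_n)$ follows from Lemmas \ref{L:gauss}(a) and \ref{L:app}(c) and a union bound.

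{\it Step 1: Parts (a) and (b).} Extend a minimizer from $P$ to $Q$ by two short paths so that it joins lattice points, rounding $x$ and $z$ away from each other. Then \eqref{E:lattice}, the bound $a \ge \Lambda$, and the monotonicity of $\Lambda$ give (a), in fact for all points of $[-n^{12},n^{12}]^2$. Choose $D$ so that $\Lambda(\pm DR, R+4) \ge 2R$ for all $R \ge 1$. Splitting a path at the point where it exits and applying (a) to both parts gives (b).

{\it Step 2: The rate.} Let $x$ and $t$ be integers with $|x| \le t$ and $t$ large, and work on $G_t$. A minimizer from $0$ to $(2x,2t)$ has action at most $Ct$, so, by (b), its position $z$ at time $t$ satisfies $|z| \le Dt^2$. Extending each of its two halves by a short path, and using \eqref{E:lattice} and the convexity of $a(\cdot,t+1)$, we obtain
\[
	a(2x,2t) \ge a(\lfloor z \rfloor,t+1) + a(2x - \lfloor z \rfloor,t+1) - Ct^{3/5} \ge 2a(x,t+1) - Ct^{3/5}.
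\]
The resulting inequality is deterministic, and it holds for all integers $t \ge 1$ after $C$ is enlarged. Thus $\tilde a(x,t) := a(x,t+2)$ satisfies $\tilde a(x,t) \le \frac12 \tilde a(2x,2t) + Ct^{3/5}$. We iterate this and use $2^{-k}\tilde a(2^kx,2^kt) \to \Lambda(x,t) = 0$ to find that $\tilde a(x,t) \le Ct^{3/5}$. Adding a short path gives \eqref{E:rate} for real $x$ and $t$.

Finally, (c) follows from \eqref{E:lattice} and \eqref{E:rate}, by joining $P$ and $Q$ with short paths to two lattice points whose relative velocity is in $[-1,1]$.
\end{proof}

\subsection{Entropy of almost straight paths}
The next lemma does not involve the noise. It is important that the bounds for the different resolutions are square-summable.

\begin{lemma}\label{L:entropy}
Fix $r \in (1,2]$, $\tau_0 > 0$, an integer $M \ge 1$, and $\mcl T := 2^M\tau_0$. Let $\gamma$ be a random path with $\gamma_0 = 0$ and $\gamma_{\mcl T} = \mcl T$, and let $v$ be the velocity of its piecewise linear interpolation at the multiples of $\tau_0$. Assume that
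\[
	\frac{1}{\mcl T}\, \EE \int_0^{\mcl T} |v-1|^r\,dt \le \omega^r.
\]
Then there are numbers $(f_j)_{j \ge 0}$ with $\sum_j f_j^2 \le C_r\omega^2$, and discrete random functions $Z_j$ defined on the multiples of $\tau_0$, such that
\[
	|Z_j - \gamma| \le \frac{8^j\tau_0}{4} \quad \text{and} \quad \Ent(Z_j) \le f_j \frac{\mcl T}{8^j\tau_0}.
\]
\end{lemma}

\begin{proof}
By scaling, we may take $\tau_0 = 1$. Let $v_n$ be the average of $v$ over dyadic intervals of length $2^n$, so that $v_0 = v$ and $v_M = 1$. For $1 \le n \le M$, let $e_n$ be the norm of $v_{n-1} - v_n$ in $L^r(\PP \otimes dt/\mcl T)$. Burkholder's square function inequality \cite{Bur}, and Minkowski's inequality for $r \le 2$, give $\sum_n e_n^2 \le C_r \omega^2$. We may assume that some $e_n$ is positive.

For a small $\kappa = \kappa(r) > 0$ and $n \in \ZZ$, set $\hat e_n := \max_k 2^{-\kappa|n-k|}e_k$. Then $\sum_n \hat e_n^2 \le C_r\omega^2$, and the ratio of consecutive terms of the sequence $2^n\hat e_n$ lies in $[2^{1-\kappa},2^{1+\kappa}]$. Let $n_j$ be the first $n$ with $2^n \hat e_n \ge 8^j$. Then $2^{n_j}\hat e_{n_j} < 4 \cdot 8^j$, and so $j \mapsto n_j$ is strictly increasing.

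At integer times, $\gamma_t - t = \sum_I c_I \phi_I(t)$. Here the sum is over the dyadic intervals $I$ of length $2^n$ with $1 \le n \le M$, the function $\phi_I$ is the tent of height one over $I$, and $|c_I| = 2^{n-1}|v_{n-1} - v_n|$ on $I$. We define $Z_j$ by rounding each $c_I$ to the nearest multiple $N_I\delta_n$ of
\[
	\delta_n := c_r 8^j 2^{-\kappa|n-n_j|},
\]
where $c_r$ is chosen so that $\sum_n \delta_n \le 8^j/4$. This gives the approximation property.

Since $N_I$ is an integer and $|N_I| \le 2|c_I|/\delta_n$, the average of $\EE|N_I|$ over the intervals of length $2^n$ is at most $x_n^r$, where
\[
	x_n := \frac{2^n e_n}{\delta_n} \le C_r\, 2^{n-n_j + 2\kappa|n-n_j|}.
\]
Comparison with a geometric distribution shows that $\Ent(N) \le C_\theta (\EE|N|)^\theta$ for every integer-valued $N$ and every $\theta \in (0,1)$. We take $r\theta = (1+r)/2$ if $n \le n_j$, and $r\theta = 1/2$ if $n > n_j$. By Jensen's inequality,
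\[
	\Ent(Z_j) \le C_r \mcl T 2^{-n_j} \sum_{i \ge 0} \left( 2^{i} 2^{-i(1-2\kappa)(1+r)/2} + 2^{-i}2^{i(1+2\kappa)/2} \right).
\]
The series converges if $\kappa$ is small. Since $2^{-n_j} \le 8^{-j}\hat e_{n_j}$, we may take $f_j := C_r \hat e_{n_j}$.
\end{proof}

\section{Fluctuations in the presence of a flat piece}\label{S:fluct}

In this section and the next, we assume \eqref{A:flat}. Define
\[
	b(t) := \max_{|x| \le t/2} a(x,t) \quad \text{and} \quad b^*(R) := 1 + \sup_{1 \le t \le R} b(t).
\]
By \eqref{E:rate}, we have $b^*(R) \le CR^{3/5}$. For $P = (x,s)$, define the box
\[
	\mcl B(P,R) := [x-DR,x+DR] \times [s,s+R].
\]
If $Q - P = (y,R)$ with $|y| \le R/2$, we let $V(P,Q)$ be the infimum of the action over the paths from $P$ to $Q$ that stay in $\mcl B(P,R)$.

\begin{lemma}\label{L:first}
For $R$ large and $P$, $Q$ as above,
\[
	\EE V(P,Q) \le b(R) + 1 \quad \text{and} \quad \EE|V(P,Q)| + \EE|A(P,Q)| \le Cb^*(CR).
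\]
\end{lemma}

\begin{proof}
We may take $P = 0$, and we write $V$ and $A$ for $V(P,Q)$ and $A(P,Q)$. By Lemma \ref{L:good}(b) and (c), $V = A$ on $G_R$. Both variables have $L^2$ norm at most $CR$, and so $0 \le \EE[V - A] \le 1$. This gives the first claim.

Set $P_\pm := (\pm 2DR,0)$, $Q_\pm := Q + P_\pm$, and $V_\pm := V(P_\pm,Q_\pm)$. The variables $V_+$ and $V_-$ are independent copies of $V$. With $O := (0,-4DR)$ and $O' := Q + (0,4DR)$, we have, for either sign,
\[
	A(O,O') \le A(O,P_\pm) + V_\pm + A(Q_\pm,O').
\]
Choose the sign for which $V_\pm$ is smaller. This choice is independent of the two other terms, which involve different time intervals. Therefore
\[
	0 \le \EE A(O,O') \le 2b(4DR) + \EE\min(V_+,V_-).
\]
It follows that
\[
	\EE|V - \EE V| \le \EE|V_+ - V_-| = 2\EE V - 2\EE\min(V_+,V_-) \le Cb^*(CR),
\]
which proves the second claim.
\end{proof}

We next show that it is unlikely for any path in a box to have a very negative action. Let $\mcl M(R)$ be the infimum of the action over all paths contained in $\mcl B(0,R)$, with arbitrary initial and final times.

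\begin{lemma}\label{L:gain}
There is a constant $C_1$ such that the following hold for all large $R$.
\begin{enumerate}[(a)]
\item $b^*(R) \ge c\sqrt{\log R}$.
\item If $m,k \ge 1$ are integers and $\beta \ge b^*(C_1 2^m R)$, then
\[
	\PP\big(\mcl M(R) < -C_1 k\beta\big) \le 2^{-mk}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1.} We claim that, for $S$ large,
\begin{equation}\label{E:nogain}
	\PP\Big( \text{some path in } [-S,S] \times [0,S] \text{ has action less than } -Cb^*(CS) \Big) \le \frac18.
\end{equation}
Set $O := (0,-2S)$ and $O' := (0,3S)$. By Lemma \ref{L:first}, there is $y = Cb^*(CS)$ such that, for each fixed $P \in [-S,S] \times [0,S]$, each of $|A(O,P)|$, $|A(P,O')|$, and $|A(O,O')|$ is at most $y$ with probability at least $9/10$.

It suffices to consider a finite family of paths $\gamma^i$, from $P_i$ to $Q_i$. Let $E$ be the event that $\mcl A(\gamma^i) < -3y$ for some $i$. Order the paths by increasing final time. The event that $i$ is the first index with this property depends only on the noise before the time of $Q_i$, and so it is independent of $A(Q_i,O')$. Hence the event $E'$ that $A(P_i,O') < -2y$ for some $i$ has probability at least $\frac9{10}\PP(E)$.

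Now order the paths by decreasing initial time. The event that $i$ is the first index with $A(P_i,O') < -2y$ is independent of $A(O,P_i)$. Thus
\[
	\frac1{10} \ge \PP\big(A(O,O') < -y\big) \ge \frac9{10}\PP(E') \ge \frac{81}{100}\PP(E),
\]
which gives \eqref{E:nogain}.

{\it Step 2: Part (a).} The rectangle $[-S,S] \times [0,S]$ contains at least $cS$ constant paths of duration one whose actions are independent normal variables, with mean $L(0)$ and variance $\|\rho\|_{L^2}^2 > 0$. With probability tending to one, the smallest of these actions is less than $-c\sqrt{\log S}$. Comparing with \eqref{E:nogain} proves (a).

{\it Step 3: Part (b).} With $S := 4D2^mR$, the rectangle contains $2^m$ translates of $\mcl B(0,R)$ in which the actions are independent. By \eqref{E:nogain}, if $C_1$ is large, then $p := \PP(\mcl M(R) < -C_1\beta)$ satisfies $(1-p)^{2^m} \ge 7/8$. Hence $p \le 2^{-m}$.

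Set $t_0 := 0$, and let $t_{i+1}$ be the infimum of the times $t > t_i$ such that some path in $[-DR,DR] \times [t_i,t]$ has action less than $-C_1\beta$. These are stopping times for the noise. The action accumulates continuously along a path, so a path with action less than $-C_1k\beta$ splits into $k$ consecutive paths with action less than $-C_1\beta$. Therefore $\mcl M(R) < -C_1k\beta$ implies that $t_k < R$. By the strong Markov property, this has probability at most $p^k$.
\end{proof}

The previous lemma concerns deviations of size $\beta$. Concavity turns it into a bound at the smaller scale $\beta/\sqrt m$.

\begin{lemma}\label{L:laplace}
There is a constant $C_2$ with the following property. Let $R$ be large, let $m \ge 1$ be an integer, assume that $\beta \ge b^*(C_1 2^m R)$, and set
\[
	\sigma := \frac{C_2\beta}{\sqrt m}.
\]
\begin{enumerate}[(a)]
\item Let $X$ be the infimum of the action over a deterministic nonempty family of paths in $\mcl B(P,R)$. If $\mu \le \min(\EE X, 2\beta)$, then $\EE e^{(\mu - X)_+/\sigma} \le 2$.
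\item If $V = V(P,Q)$ with $Q - P = (\pm R/2,R)$, then $\EE e^{|V - \EE V|/\sigma} \le 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be as in (a), and let $\varphi$ be given by Lemma \ref{L:gauss}(b). For $y \ge \sqrt m$, the integer $k := \lceil 4y^2/m \rceil$ satisfies $2^{-mk} < e^{-2y^2} \le \PP(g \ge y)$. Lemma \ref{L:gain}(b) therefore gives
\[
	\varphi(y) \le C_1 k\beta \le 5C_1\beta\, \frac{y^2}{m} \quad \text{for } y \ge \sqrt m.
\]
Suppose that $\mu \le -\varphi(0)$ and $\mu \le C\beta$. The function $\varphi + \mu$ is nonpositive on $(-\infty,0]$, and on $[0,\sqrt m]$ it lies below its chord. Hence
\begin{equation}\label{E:chord}
	(\varphi(y) + \mu)_+ \le \frac{C\beta}{\sqrt m}\,(|y| + y^2) \quad \text{for all } y \in \RR.
\end{equation}
By Jensen's inequality, $\EE X \le -\varphi(0)$. Part (a) now follows from \eqref{E:chord} if $C_2$ is large.

For (b), take $X = V$. Its median $-\varphi(0)$ is at most $C\beta$ by Lemma \ref{L:first}, provided that $C_1$ was chosen large. Thus \eqref{E:chord} holds with $\mu = -\varphi(0)$. Convexity gives $|\varphi(y) - \varphi(0)| \le \varphi(|y|) - \varphi(0)$, and (b) follows after enlarging $C_2$.
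\end{proof}

\section{Strict convexity}\label{S:proof}

\subsection{Gates}
Fix $\tau > 0$ and set $T := 7\tau$. A \emph{gate} with index $k$ is a pair of points of the form
\[
	P_k = (x_k + \varsigma_k\tau/4,\ kT) \quad \text{and} \quad Q_k = (x_k - \varsigma_k\tau/4,\ kT + \tau),
\]
where $x_k \in \RR$ and $\varsigma_k \in \{-1,1\}$. A path $\gamma$ \emph{passes} this gate if
\[
	\varsigma_k(\gamma_{kT} - x_k) \le \tau/4 \quad \text{and} \quad \varsigma_k(\gamma_{kT+\tau} - x_k) \ge -\tau/4.
\]
In that case, $\gamma$ meets every path from $P_k$ to $Q_k$. Note that $\EE A(P_k,Q_k) \le b(\tau)$, and that the time from $P_k$ to $Q_{k+1}$ is $8\tau$.

\begin{lemma}\label{L:gates}
Fix deterministic gates with indices $0,\ldots,\ell$. Let $X$ be the infimum of the action over a deterministic nonempty family of paths from $P_0$ to $Q_\ell$, each of which passes the gates $1,\ldots,\ell-1$. Define $w$ by $\sum_{k=0}^{\ell-1}(Q_{k+1} - P_k) = 8\ell\tau\,(w,1)$. Then
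\[
	\EE X - b(\tau) \ge \ell\,\big[ a(8\tau w,8\tau) - b(\tau) \big].
\]
\end{lemma}

\begin{proof}
A path $\gamma$ in the family meets a minimizer from $P_k$ to $Q_k$ for each $1 \le k \le \ell-1$. Exchanging the paths at these points produces one path from $P_k$ to $Q_{k+1}$ for each $0 \le k \le \ell-1$. Hence
\[
	X + \sum_{k=1}^{\ell-1} A(P_k,Q_k) \ge \sum_{k=0}^{\ell-1} A(P_k,Q_{k+1}).
\]
We conclude by taking expectations and using the convexity of $a(\cdot,8\tau)$.
\end{proof}

\subsection{Comparison of scales}
The following is the main estimate of the paper.

\begin{theorem}\label{T:scales}
Assume \eqref{A:flat}. There are constants $C$ and $m_0$ with the following property. For every $\eps \in (0,1)$, all $\tau_0$ sufficiently large depending on $\eps$, and all integers $m \ge m_0$ with $8^m \le \tau_0^{1/5}$,
\[
	\sum_{j=0}^{m-1} \big( b(8^{j+1}\tau_0) - b(8^j\tau_0) \big)_+ \le C\eps\, b^*\!\left( \frac{64^m\tau_0}{\eps} \right).
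\]
\end{theorem}

\begin{proof}
Set
\[
	\beta := b^*\!\left( \frac{64^m\tau_0}{\eps} \right), \quad \sigma := \frac{C_2\beta}{\sqrt m}, \quad \text{and} \quad \ell := \left\lceil \frac{\sqrt m}{\eps} \right\rceil.
\]
For $\tau_0$ large, we have $2\beta \le \tau_0$ by \eqref{E:rate}, and $\sigma \ge c$ by Lemma \ref{L:gain}(a). If $m_0$ is large, then Lemma \ref{L:laplace} applies, with this $\beta$, to every $R \in [\tau_0, 8^m\ell\tau_0]$.

By convexity, the maximum that defines $b(t)$ is attained at $x = t/2$ or at $x = -t/2$. The reflection $x \mapsto -x$ preserves both \eqref{A:flat} and $b$. It is therefore enough to bound the sum over those $j$ for which, with $\tau := 8^j\tau_0$,
\begin{equation}\label{E:j}
	b(8\tau) = a(4\tau,8\tau) \quad \text{and} \quad \eta_j := b(8\tau) - b(\tau) > 0.
\end{equation}

{\it Step 1: A long minimizer with extreme velocity.} Choose $\mcl T = 2^M\tau_0 \in [\tau_0^{10},2\tau_0^{10}]$, and let $G := G_{\tau_0}$ be the event from Lemma \ref{L:good}. On $G$, let $\gamma$ be a measurably chosen minimizer from $0$ to $(\mcl T,\mcl T)$. Then $\mcl A(\gamma) \le C\mcl T^{3/5}$ and $|\gamma| \le D\mcl T$. Outside of $G$, set $\gamma_t := t$. Let $v$ be the velocity of the interpolation of $\gamma$ at the multiples of $\tau_0$, and set $\tilde v := \tau_0 v/(\tau_0+4)$. Applying Lemma \ref{L:good}(a) to each step of length $\tau_0$, we find that
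\[
	\frac1{\mcl T}\int_0^{\mcl T} \oline L(\tilde v)\,dt \le C\tau_0^{-2/5} \quad \text{and} \quad \frac1{\mcl T}\int_0^{\mcl T} (1 - \tilde v)\,dt = \frac{4}{\tau_0+4}.
\]
Let $r := \min(q',2)$. By \eqref{A:flat} and the growth of $\oline L$, for each $\delta > 0$ there is $C_\delta$ such that
\[
	|y-1|^r \le \delta + 2(1-y) + C_\delta \oline L(y) \quad \text{for all } y \in \RR.
\]
It follows that
\begin{equation}\label{E:straight}
	\frac1{\mcl T}\int_0^{\mcl T} |v-1|^r\,dt \le \omega^r,
\end{equation}
where $\omega = \omega(\tau_0)$ is deterministic and tends to $0$ as $\tau_0 \to \infty$. Let $Z_j$ and $f_j$ be given by Lemma \ref{L:entropy}.

{\it Step 2: Placing the gates.} Fix $j < m$ satisfying \eqref{E:j}, and set
\[
	\tau := 8^j\tau_0, \quad T := 7\tau, \quad R := 8\ell\tau, \quad \text{and} \quad N := \left\lfloor \frac{\mcl T - \tau}{\ell T} \right\rfloor.
\]
Since $\ell T \le \tau_0^2$, we have $N \ge \mcl T^{3/5}$ and $N \ge \mcl T/(2\ell T)$.

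For each possible value $z$ of $Z_j$, define gates with indices $0,\ldots,N\ell$ as follows. We set $x_k := \frac12(z(kT) + z(kT+\tau))$, and we set $\varsigma_k := 1$ if $z(kT+\tau) \ge z(kT)$ and $\varsigma_k := -1$ otherwise. Because $|Z_j - \gamma| \le \tau/4$, the path $\gamma$ passes all the gates associated with $Z_j$.

For $0 \le i < N$, let $X_i(z)$ be the infimum of the action over the paths from $P_{i\ell}$ to $Q_{(i+1)\ell}$ that stay in $\mcl B(P_{i\ell},R)$ and pass the $\ell - 1$ gates in between. We set $X_i(z) := +\infty$ if there is no such path. Let $w_i(z)$ be the corresponding velocity from Lemma \ref{L:gates}, and set $V_i(z) := V(P_{i\ell},Q_{i\ell})$.

By \eqref{E:j}, the convex function $w \mapsto a(8\tau w,8\tau)$ has a subgradient $\zeta \ge 0$ at $w = 1/2$. Define the deterministic numbers
\[
	s_i(z) := \min\Big\{ \beta,\ \max\big\{ -\beta,\ \ell\eta_j + \ell\zeta\,(w_i(z) - 1/2) \big\} \Big\}.
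\]
Lemma \ref{L:gates}, together with $\EE X_i(z) \ge 0$ and $b(\tau) \le \beta$, gives
\begin{equation}\label{E:signal}
	b(\tau) + s_i(z) \le \min\big( \EE X_i(z),\, 2\beta \big).
\end{equation}

{\it Step 3: A lower bound for the $s_i$.} We claim that, if $\tau_0$ is large, then
\begin{equation}\label{E:lower}
	\sum_{i=0}^{N-1} s_i(Z_j) \ge \frac N2 \min(\beta,\ell\eta_j).
\end{equation}
Set
\[
	\theta_i := \frac{1}{8\ell\tau}\int_{i\ell T}^{(i+1)\ell T + \tau} |v-1|\,dt.
\]
For the gates associated with $Z_j$, we have $x_{(i+1)\ell} - x_{i\ell} \ge 7\ell\tau - 8\ell\tau\theta_i - \tau/2$. Consequently,
\[
	w_i(Z_j) \ge \frac{x_{(i+1)\ell} - x_{i\ell} - \ell\tau/2}{8\ell\tau} \ge \frac34 - \theta_i.
\]
Let $\mu := \min(\beta, \ell\eta_j + \ell\zeta/8)$. If $\theta_i \le 1/8$, then $s_i(Z_j) \ge \mu$. If $\theta_i > 1/8$, then
\[
	s_i(Z_j) \ge -\min(\beta,\ell\zeta\theta_i) \ge -8\theta_i\mu.
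\]
In both cases, $s_i(Z_j) \ge \mu(1 - 16\theta_i)$. By \eqref{E:straight}, $\sum_i \theta_i \le 4\omega N$, and so \eqref{E:lower} holds once $\omega \le 1/128$.

{\it Step 4: An upper bound for the $s_i$.} Define
\[
	Y_i(z) := \big( b(\tau) + s_i(z) - X_i(z) \big)_+ + |V_i(z) - \EE V_i(z)|.
\]
We work on $G$, with the gates associated with $Z_j$. For $0 \le i \le N$, let $\pi^i$ be a minimizer from $P_{i\ell}$ to $Q_{i\ell}$, and let $S_i$ be a point where it meets $\gamma$. Denote by $\pi^i_+$ the part of $\pi^i$ after $S_i$. Let $\gamma^i$ be the path that follows $\pi^i$ from $P_{i\ell}$ to $S_i$, then $\gamma$ from $S_i$ to $S_{i+1}$, and then $\pi^{i+1}_+$. We have
\begin{equation}\label{E:telescope}
	\sum_{i=0}^{N-1} \big[ \mcl A(\gamma^i) - \mcl A(\pi^i) \big] = A(S_0,S_N) + \mcl A(\pi^N_+) - \mcl A(\pi^0_+) \le C\mcl T^{3/5}.
\end{equation}
Indeed, by Lemma \ref{L:good}(a) and (c), every sub-path of $\gamma$ or of $\pi^i$ has action at most $C\mcl T^{3/5}$ in absolute value.

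The path $\gamma^i$ passes the gates between its endpoints. It either stays in $\mcl B(P_{i\ell},R)$ or, by Lemma \ref{L:good}(b), has action at least $R \ge 2\beta$. Thus $\mcl A(\gamma^i) \ge \min(X_i(Z_j),2\beta)$. In addition, $\mcl A(\pi^i) \le V_i(Z_j)$, and $\EE V_i(z) \le b(\tau) + 1$ for every $z$ by Lemma \ref{L:first}. Hence
\[
	\mcl A(\gamma^i) - \mcl A(\pi^i) \ge s_i(Z_j) - 1 - Y_i(Z_j).
\]
Combining this with \eqref{E:lower} and \eqref{E:telescope}, and using $\PP(G) \ge 1/2$ and $Y_i \ge 0$, we obtain
\begin{equation}\label{E:upper}
	\frac N4 \min(\beta,\ell\eta_j) \le CN + \EE\sum_{i=0}^{N-1} Y_i(Z_j).
\end{equation}

{\it Step 5: The dependence of the gates on the noise.} For fixed $z$, Lemma \ref{L:laplace}, \eqref{E:signal}, and the Cauchy-Schwarz inequality give $\EE e^{Y_i(z)/(2\sigma)} \le 2$. The variable $Y_i(z)$ depends only on the noise in the time interval $[i\ell T,(i+1)\ell T + \tau]$. The terms with even index are therefore independent, and so are those with odd index. It follows that $Y(z) := \sum_i Y_i(z)/(4\sigma)$ satisfies $\EE e^{Y(z)} \le e^N$.

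Let $p(z) := \PP(Z_j = z)$. By Jensen's inequality,
\[
	\EE Y(Z_j) - \Ent(Z_j) \le \log \EE\left[ p(Z_j)e^{Y(Z_j)} \right] \le \log \sum_z p(z)\,\EE e^{Y(z)} \le N.
\]
Lemma \ref{L:entropy} gives $\Ent(Z_j) \le C\ell f_jN$. Since $\sigma \ge c$, the inequality \eqref{E:upper} becomes
\begin{equation}\label{E:key}
	\min(\beta,\ell\eta_j) \le \frac{C\beta}{\sqrt m}\,(1 + \ell f_j).
\end{equation}

{\it Step 6: Summation.} We have $\ell f_j \le C\sqrt m\,\omega/\eps$. If $m_0$ is large, and $\tau_0$ is large depending on $\eps$, then the right-hand side of \eqref{E:key} is less than $\beta$. The minimum on the left then equals $\ell\eta_j$, and so
\[
	\eta_j \le C\beta\left( \frac{\eps}{m} + \frac{f_j}{\sqrt m} \right).
\]
There are at most $m$ values of $j$, and $\sum_j f_j^2 \le C\omega^2$. The Cauchy-Schwarz inequality yields $\sum_j \eta_j \le C\beta(\eps + \omega) \le C\eps\beta$.
\end{proof}

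\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T:main}]
A finite, superlinear, convex function on $\RR$ is strictly convex if and only if its conjugate is $C^1$. It therefore suffices to derive a contradiction from \eqref{A:flat}.

The sequence $\beta_n := b^*(8^n)$ is nondecreasing. By Lemma \ref{L:gain}(a) and \eqref{E:rate},
\begin{equation}\label{E:apriori}
	c\sqrt n \le \beta_n \le C\,8^{0.6n}.
\end{equation}
Every $t \in (8^n,8^{n+m}]$ has the form $8^j\tau_0$ with $j \le m$ and $\tau_0 \in (8^{n-1},8^n]$. Hence Theorem \ref{T:scales}, with $\eps = 8^{-k}$, shows that, for each integer $k \ge 1$ and all $n$ large depending on $k$,
\begin{equation}\label{E:recursion}
	\beta_{n+m} \le \beta_n + C\,8^{-k}\beta_{n+2m+k} \quad \text{for } m_0 \le m \le n/6.
\end{equation}

{\it Step 1.} We claim that $\beta_{n+1} \le 8^{0.7}\beta_n$ for all large $n$. Fix $k$ so that $C\,8^{-k}8^{0.7(m_0+k)} \le 1/2$, and suppose that $\beta_{n_1+1} > 8^{0.7}\beta_{n_1}$ for some large $n_1$. By \eqref{E:apriori}, the sequence $8^{-0.7n}\beta_n$ attains its maximum over $n \ge n_1$ at some $n_2$, and necessarily $n_2 > n_1$. Then
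\[
	\beta_{n_2-m_0} \le \beta_{n_2-1} \le 8^{-0.7}\beta_{n_2} \quad \text{and} \quad \beta_{n_2+m_0+k} \le 8^{0.7(m_0+k)}\beta_{n_2}.
\]
Now \eqref{E:recursion}, with $n = n_2 - m_0$ and $m = m_0$, gives $\beta_{n_2} \le (8^{-0.7} + 1/2)\beta_{n_2}$. This is false, and the claim follows.

{\it Step 2.} By Step 1, $\beta_{n+2m+k} \le 8^{0.7k}\beta_{n+2m}$. Thus \eqref{E:recursion} implies that, for every $\eps > 0$, there is $n_0$ such that
\begin{equation}\label{E:recursion2}
	\beta_{n+m} \le \beta_n + \eps\beta_{n+2m} \quad \text{for } n \ge n_0 \text{ and } m_0 \le m \le n/6.
\end{equation}
Fix $\delta \in (0,1)$, and take $\eps := \delta\min(1/16, 8^{-1.4m_0})$. We show by induction on $i$ that, for $m = 2^im_0$,
\begin{equation}\label{E:slow}
	\beta_{n+m} \le (1+\delta)\beta_n \quad \text{for all } n \ge \max(n_0,6m).
\end{equation}
For $i = 0$, this follows from \eqref{E:recursion2} and Step 1. If \eqref{E:slow} holds for $m$, and $n \ge \max(n_0,12m)$, then four applications of it give $\beta_{n+4m} \le 16\beta_n$. Then \eqref{E:recursion2}, with $2m$ in place of $m$, gives \eqref{E:slow} for $2m$.

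{\it Step 3.} For each large $n$, some $m = 2^im_0$ lies in $(n/12,n/6]$. Hence $\beta_{\lceil 13n/12 \rceil} \le (1+\delta)\beta_n$, and iterating gives
\[
	\beta_n = O\big( n^{\log(1+\delta)/\log(13/12)} \big).
\]
For small $\delta$, this contradicts the lower bound in \eqref{E:apriori}.
\end{proof}

\section{Applications}\label{S:apps}

\begin{proof}[Proof of Theorem \ref{T:apps}]
(a) As in subsection \ref{SS:norm}, we may assume that $v = 0$ and that \eqref{A:norm} holds. Theorem \ref{T:main} then gives $\oline L > 0$ away from $0$. By the Borel-Cantelli lemma, with probability one, the event $G_n$ occurs for all large integers $n$. Take $n = \lceil t \rceil$. By \eqref{E:lattice} and the bound on short paths, $A(0,(0,t)) \le o(t)$.

Fix $\delta > 0$. If a path from $0$ to $(0,t)$ reaches the position $\pm\delta t$, we apply Lemma \ref{L:good}(a) before and after that point. The action of the path is then at least $\Lambda(\pm\delta t,t+4) - Ct^{3/5}$, which exceeds a positive multiple of $t$ for large $t$. Such a path is therefore not a minimizer.

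(b) The upper bound on the curvature comes from the shear argument of \cite{BD}. The assumption implies that $L(v+h) + L(v-h) \le 2L(v) + h^2/\lambda$. Adding the function $r \mapsto hr$ to all paths does not change the joint law of their stochastic integrals, and so
\[
	a(x \pm ht,t) = \EE \min_{\gamma_0 = 0,\ \gamma_t = x} \left\{ \int_0^t L(\dot\gamma_r \pm h)\,dr + \int_0^t dW(\gamma_r,r) \right\}.
\]
Testing both minima with a minimizer for $A(0,(x,t))$ gives
\[
	a(x+ht,t) + a(x-ht,t) \le 2a(x,t) + \frac{th^2}{\lambda}.
\]
Hence $\oline L(v) - v^2/(2\lambda)$ is concave, and $\oline H(p) - \lambda p^2/2$ is convex. By Theorem \ref{T:main}, $\oline H'$ is continuous. It is also strictly increasing and onto, and therefore a homeomorphism.
\end{proof}

\appendix

\section{Bounds on stochastic integrals}\label{S:app}

The following estimates are analogous to those in the appendix of \cite{CS}. By \eqref{A:H}, there is $\delta > 0$ such that $L(v) \ge 3\delta|v|^{q'} - C$.

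\begin{lemma}\label{L:app}
\begin{enumerate}[(a)]
\item With probability one, the minimum defining $A(P,Q)$ is attained for all $P$ and $Q$.
\item For all integers $t \ge 1$,
\[
	\EE \exp \sup_{\gamma_0 = 0} \left\{ \delta\int_0^t |\dot\gamma_r|^{q'}dr - \mcl A(\gamma) \right\} \le C^t.
\]
\item The supremum of the action over the straight paths that start in a given unit square, have duration in $[1,2]$, and have displacement at most $10$, has Gaussian tails.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\eps > 0$ with $1 + \eps < q'$. The fields $W$ and $W_x$ are Gaussian, continuous, and stationary in $x$, so their suprema over bounded sets have Gaussian tails. Together with \eqref{E:ibp}, this gives (c). It also shows that
\[
	\Xi := \sup_{x \in \RR,\ 0 \le t \le 1} \frac{|W(x,t)| + |W_x(x,t)|}{(1+|x|)^\eps}
\]
has finite moments of all orders. For a path on $[0,1]$ with $\gamma_0 \in [0,1]$, \eqref{E:ibp} yields
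\begin{equation}\label{E:intbound}
	\left| \int_0^1 dW(\gamma_r,r) \right| \le \Xi\left( 2 + \int_0^1 |\dot\gamma_r|\,dr \right)^{1+\eps}.
\end{equation}
Similar bounds hold on every bounded time interval. The action is therefore coercive and weakly lower semicontinuous on $W^{1,q'}$, which proves (a).

For integers $k$ and $i$, define
\[
	M_{k,i} := \sup_{\gamma_k \in [i,i+1]} \left\{ -\int_k^{k+1} dW(\gamma_r,r) - \delta\int_k^{k+1}|\dot\gamma_r|^{q'}dr \right\}.
\]
These variables have a common law, and those with different $k$ are independent. Their mean is finite by \eqref{E:intbound}, and so $\EE e^{M_{k,i}} \le C$ by Gaussian concentration. If $i_k := \lfloor \gamma_k \rfloor$, then
\[
	\delta\int_0^t|\dot\gamma_r|^{q'}dr - \mcl A(\gamma) \le \sum_{k=0}^{t-1}\left[ C + M_{k,i_k} - \delta\big(|i_{k+1} - i_k| - 1\big)_+^{q'} \right].
\]
Part (b) follows upon exponentiating, summing over all integer sequences $(i_k)$ with $i_0 = 0$, and taking expectations.
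\end{proof}

\end{document}
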